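# SPIN SUPERDIFFUSION AND THOULESS NUMBER IN THE QUANTUM HEISENBERG CHAIN AT ALL TEMPERATURES

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We prove that in the spin-1/2 Heisenberg chain, ferromagnetic or antiferromagnetic, the time-dependent spin diffusion coefficient grows as $t^{1/3+o(1)}$ at every temperature $T>0$. The proofs of this law known to us are restricted to $T=\infty$. It follows that the spin conductance has no Drude peak, that its weight below the frequency $\omega$ is $\omega^{2/3+o(1)}$, and that the Thouless energy of $N$ sites is $N^{-3/2+o(1)}$. We use no hydrodynamic assumption, string hypothesis or high-temperature expansion.

## 1. Introduction

Kopietz [1] showed that spin transport in a Heisenberg ferromagnet can be characterized, like conduction in a metal, by a Thouless number. For a chain of $N$ sites, with $\hbar$ and the lattice spacing set to unity, it is

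$$g_0=E_c/\Delta,\qquad E_c=D_s/N^2,\qquad \Delta=(N\chi)^{-1},\tag{1.1}$$

where $D_s$ is the spin diffusion coefficient and $\chi$ the susceptibility. Assuming that spin diffuses, he deduced that the spin conductance $g(\omega)$ has no Drude peak. From a Gaussian extrapolation of the short-time expansion at $T=\infty$ he obtained, for dimension $d$ and spin $S$,

$$\frac{D_s}{J}\approx\Big[\frac{\pi S(S+1)}{3}\Big]^{1/2}\Big[4d-2-\frac{3}{4S(S+1)}\Big]^{-1/2}.\tag{1.2}$$

He stressed that the assumption was unproved, and that neither a perfect conductor nor an insulator could be excluded.

Here we treat the case $d=1$, $S=1/2$ without this assumption and at all temperatures. We measure time in units of $1/|J|$ and write

$$H=-\sum_x\mathbf S_x\cdot\mathbf S_{x+1},\qquad \dot{\mathbf S}_x=\mathbf j_x-\mathbf j_{x-1},\qquad \mathbf j_x=\mathbf S_x\times\mathbf S_{x+1}.\tag{1.3}$$

Brackets denote the average in the infinite chain with weight $e^{-\beta H}$. The parameter $\beta=J/T$ is any real number, and $\beta<0$ describes the antiferromagnet. With $Q_x(t)=\int_0^tj^z_x(u)\,du$, define

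$$M(t)=\sum_x\langle Q_x(t)Q_0(t)\rangle=\sum_xx^2\,\mathrm{Re}\,\langle[S^z_x(t)-S^z_x]S^z_0\rangle,\qquad D_s(t)=\frac{M(t)}{2\chi_0t},\tag{1.4}$$

where $\chi_0=T\chi=\sum_x\langle S^z_xS^z_0\rangle$. If the Kubo integral for $D_s$ converged, $D_s(t)$ would tend to it.

Simulations [2] indicate instead that $M(t)\sim t^{4/3}$, which corresponds to the dynamical exponent $z=3/2$. Generalized hydrodynamics explains the divergence of $D_s$ [3] and the exponent [4], and neutron scattering at finite temperature supports it [5]. Rigorous work has dealt with $T=\infty$. Prosen [6] excluded an insulator by means of a bilinear, almost conserved operator. Recently Takasan [7] proved $M(t)=t^{4/3+o(1)}$, together with crossover exponents for the XXZ chain. He also reports an independent derivation of the exponent [8] and two manuscripts that obtain the prefactor [9]. We know Refs. [8,9] only through his account.

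We take our strategy from Ref. [7], which credits a related construction to Ref. [9]. Conjugation with an auxiliary-spin transfer matrix changes the current by a time derivative, and an average over repeated conjugations with several spin sizes makes the remainder small. The estimates of Ref. [7] are made with the normalized trace, in which different spins are independent. On $\ell$ sites a thermal density matrix differs from the trace by a factor exponential in $\ell$, so those estimates do not carry over. Does an auxiliary spin lose its memory equally fast in a correlated state? Can the averaged current still be controlled? Is the anomalous part of the current present at every temperature? We shall show that all three answers are positive.

## 2. Auxiliary spins and spin current

### 2.1. The thermal state

Below, $C$ and $c$ are positive constants that depend only on $\beta$ and on fixed exponents. We write $\|X\|$ for the operator norm, $\mathrm{tr}$ for a normalized trace, and

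$$(X,Y)=\langle X^\dagger Y\rangle,\qquad\|X\|_2^2=(X,X),\qquad\|X\|_\varrho^2=\varrho(X^\dagger X).$$

In these norms, auxiliary spins not covered by the state are averaged with $\mathrm{tr}$. If $\varrho$ is a state of some sites only, $\varrho(X)$ denotes the partial expectation. The completion of the local operators in $\|\cdot\|_2$ is a Hilbert space $\mathcal K$.

We use the following standard facts [10–12]. The infinite chain has a unique equilibrium (KMS) state. It is the local limit of the Gibbs states of finite chains with any bounded boundary terms, and the dynamics of these chains converges in norm on local operators. Both in the infinite chain and in finite open chains,

$$|\langle XY\rangle-\langle X\rangle\langle Y\rangle|\le Ce^{-cr}\|X\|\,\|Y\|\tag{2.1}$$

if the support of $X$ lies at least $r$ sites to the left of that of $Y$.

Our main tool is a decomposition proved in the appendix. Let $\rho$ be the Gibbs state of a finite open chain. Its left end may be coupled to an extra finite system by a term of norm at most one. Mark $r$ sites with spacing $b$, at least $b$ sites from the ends. There are probabilities $p_{\mathcal C}$ and states $\varrho_{\mathcal C}$, labelled by the subsets $\mathcal C$ of the marks, such that in trace norm

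$$\Big\|\rho-\sum_{\mathcal C}p_{\mathcal C}\,\varrho_{\mathcal C}\Big\|_1\le Cre^{-b}.\tag{2.2}$$

We call the sites of $\mathcal C$ *free*. The decomposition has three properties.

(a) The state $\varrho_{\mathcal C}$ is a product of maximally mixed states on the free sites and of states on the remaining intervals. Each factor not containing the extra system is invariant under spin rotations and time reversal.

(b) Each mark is free with probability at least $c$, whatever the status of the others.

(c) Let $x$ be free, and fix the status of the marks to its right. Averaging over the other marks gives, to the left of $x$, the Gibbs state of the chain ending at $x-1$, up to $Cre^{-b}$.

As a first application take $b\approx\ln^2R$. The free sites make the variance of $\sum_{x=1}^RS^z_x$ diverge with $R$. By Eq. 2.1 this variance is $\chi_0R+O(1)$, so $\chi_0>0$.

### 2.2. Loss of memory

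Let $\mathbf A$ be an auxiliary spin acting on a space $V_n$ of dimension $n\ge2$, and let $\boldsymbol\sigma_x=2\mathbf S_x$. The gate

$$L_x=(1+2\,\boldsymbol\sigma_x\cdot\mathbf A)/n\tag{2.3}$$

is Hermitian, unitary, and invariant under joint rotations and time reversal. A *row* on $[x,x']$ is the product $U=L_{x'}\cdots L_x$. If $P_y$ exchanges the spins $y$ and $y+1$, the Pauli algebra gives Sutherland's relation [13],

$$[P_y,L_{y+1}L_y]=\tfrac2n(L_{y+1}-L_y).$$

Consider $h$ rows with separate auxiliary spins, $\mathbb U=U_h\cdots U_1$. Summing over the bonds of $[x,x']$ gives $(\sum P_y+B^+)\mathbb U=\mathbb U(\sum P_y+B^-)$, where

$$B^-=\frac2n\sum_{i=1}^hL^1_x\cdots L^{i-1}_xL^i_xL^{i-1}_x\cdots L^1_x,\qquad B^+=\frac2n\sum_{i=1}^hL^h_{x'}\cdots L^{i+1}_{x'}L^i_{x'}L^{i+1}_{x'}\cdots L^h_{x'}.$$

Since $H=-\frac12\sum P_y$ up to a constant, the rows connect two Gibbs states with boundary terms,

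$$\mathbb U\rho^-\mathbb U^\dagger=\rho^+,\qquad\rho^\pm\propto\exp\Big[\frac\beta2\Big(\sum P_y+B^\pm\Big)\Big].\tag{2.4}$$

Let $X$ act on $V_n$ and on finitely many sites $x>0$. Put $X_R=U^\dagger XU$, with $U$ the row on $(-R,0]$, and $X^{(R)}=\mathrm{tr}_AX_R$. We want to show that $X_R$ hardly acts on $V_n$ when $R\gg n^2$.

Realize $V_n$ by $n-1$ Schwinger bosons, and define $\partial X=a_1^\dagger Xa_2^\dagger-a_2^\dagger Xa_1^\dagger$, which maps $V_{n-1}$ to $V_{n+1}$. In the appendix we verify that

$$\|\partial X\|_{\rm HS}^2\ge2\|X-\mathrm{tr}_AX\|_{\rm HS}^2,\qquad\partial(L_xXL_x)=\frac4{n^2}(\boldsymbol\sigma_x\cdot\mathbf A)\,\partial X\,(\boldsymbol\sigma_x\cdot\mathbf A).\tag{2.5}$$

Here HS is the Hilbert–Schmidt norm in the auxiliary indices, and the second relation holds if $X$ acts trivially on site $x$. It is a form of the fusion relation [14]. On $V_p$ define the row-ordered product $W_p(z)=\prod_x(\boldsymbol\sigma_x\cdot\mathbf A+\frac12+z)$ over the $R$ sites, and put $W_p=W_p(-\frac12)$. Then

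$$\partial X_R=(4/n^2)^R\,W_{n+1}^\dagger\,(\partial X)\,W_{n-1}.\tag{2.6}$$

To bound $W_p$ we introduce

$$\varphi_p(z)=2\,\frac{\Gamma(\frac{p+4}4+\frac z2)\,\Gamma(\frac{p+2}4-\frac z2)}{\Gamma(\frac{p+2}4+\frac z2)\,\Gamma(\frac p4-\frac z2)},\qquad\varphi_p=\varphi_p(-\tfrac12).$$

In the strip $-1\le\mathrm{Re}\,z\le0$ this function has no zeros or poles and grows like $|z|$. On both edges its modulus is $[p^2/4+(\mathrm{Im}\,z)^2]^{1/2}$. The maximum principle for $1/\varphi_p(z)$ gives $\varphi_p\ge p/2$, and the functional equation of $\Gamma$ gives $\varphi_{n-1}\varphi_{n+1}=n^2/4$.

On the right edge, $W_p(z)/\varphi_p(z)^R$ is unitary. On the left edge it becomes unitary after the transposition of $V_p$ that sends $\mathbf A$ to $-\mathbf A$. This partial transposition changes the operator norm by at most a factor $p$, and leaves $\|\cdot\|_\varrho$ unchanged for every state $\varrho$ of the chain. The three-lines theorem therefore yields

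$$\|W_p\|\le p^{1/2}\varphi_p^R,\qquad\|W_p\|_\varrho\le\varphi_p^R.\tag{2.7}$$

Now evaluate $W_p^\dagger W_p$ in $\varrho_{\mathcal C}$, starting with the innermost factors. By Schur's lemma, an interval of length $R'$ in a rotation-invariant state contributes a scalar. By Eq. 2.7 this scalar is at most $\varphi_p^{2R'}$. A free site contributes $(p^2-1)/4\le(1-p^{-2})\varphi_p^2$. With $r=\lfloor R/b\rfloor$ marks, Eq. 2.2 and property (b) give

$$\varphi_p^{-2R}\|W_p\|_2^2\le(1-c/p^2)^r+Cpre^{-b}.$$

Choose $b=\lceil\sqrt R/n\rceil$. In Eq. 2.6 use this estimate for $W_{n-1}$, the operator norm for $W_{n+1}$, and $\|\partial X\|\le2n\|X\|$. The first relation in Eq. 2.5 then gives, for $R\ge n^2$,

$$n\,\|X_R-X^{(R)}\|_2\le\varepsilon_n(R)\|X\|,\qquad\varepsilon_n(R)=CR^Ce^{-c\sqrt R/n}.\tag{2.8}$$

### 2.3. Symmetries of the thermal state

Call a sequence of states $\varrho_N$ of the chain $[-N,N]$ and of some auxiliary spins *admissible* if its chain marginals converge locally to the thermal state. Any state of $V_n$ and a set of sites is bounded by $n^2$ times the product of $\mathrm{tr}_A$ and its marginal on those sites. Gates on the sites $x\le-R$ commute with $X^{(R)}$ and do not change the marginal on $x>-R$. Hence Eq. 2.8 implies

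$$\limsup_{N\to\infty}\|X_N-X^{(R)}\|_{\varrho_N}\le\varepsilon_n(R)\|X\|.\tag{2.9}$$

The same argument in the thermal state shows that $X^{(R)}$ has a limit in $\mathcal K$, from which it differs by at most $\varepsilon_n(R)\|X\|$.

For a local operator $O$ we can therefore define $\Phi_nO=\lim\mathrm{tr}_AU^\dagger OU$, where the row grows to cover the chain. Its approximants have norm at most $\|O\|$ and enlarge the support only to the left. The map $\Phi_n$ commutes with translations and rotations. We need four further properties.

*Unitarity.* Both $\rho^-$ and $\rho^+$ are admissible. Apply Eq. 2.9 to $\rho^-(U^\dagger Z^\dagger U\,U^\dagger OU)=\rho^+(Z^\dagger O)$. This gives $(\Phi_nZ,\Phi_nO)=(Z,O)$. Since $U^\dagger$ is the mirror image of $U$, the identity $\rho^-(Z^\dagger U^\dagger OU)=\rho^+(UZ^\dagger U^\dagger O)$ shows that the adjoint of $\Phi_n$ is its mirror image. Thus $\Phi_n$ is unitary on $\mathcal K$, and $\Phi_n^{-1}$ enlarges supports only to the right.

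As $\Phi_n1=1$, a row maps admissible sequences to admissible sequences. We may thus iterate Eq. 2.9. For rows of any dimensions $n_1,\dots,n_h$,

$$\lim_{N\to\infty}\varrho_N(Z^\dagger\mathbb U^\dagger O\,\mathbb U)=(Z,\Phi_{n_1}\cdots\Phi_{n_h}O).\tag{2.10}$$

*Time evolution.* A row intertwines the Hamiltonians with boundary terms $B^-$ and $B^+$. Their dynamics have the same limit, and Eq. 2.10 extends to norm limits of local operators. Taking $\varrho_N=\rho^-$ gives $(Z,\Phi_n[O(t)])=(Z(-t),\Phi_nO)$. So $\Phi_n$ commutes with time evolution.

*Commutativity.* For two auxiliary spins, $L_xL_x'$ is a combination of $1$, $\mathbf A\cdot\mathbf A'$, $\boldsymbol\sigma_x\cdot(\mathbf A+\mathbf A')$ and $\boldsymbol\sigma_x\cdot(\mathbf A\times\mathbf A')$. Reversing the order changes only the sign of the last term. The vector $\mathbf A\times\mathbf A'$ is a commutator with $\mathbf A\cdot\mathbf A'$, so it changes the total auxiliary spin by exactly one. The unitary that equals $\pm1$ alternately on the total-spin multiplets therefore conjugates $UU'$ into $U'U$ [13]. Eq. 2.10, with the trace on both auxiliary spins, gives $\Phi_n\Phi_{n'}=\Phi_{n'}\Phi_n$.

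*The current.* Let $\mathbf m^{(n)}_0=-\lim_R\mathbf A^{(R)}$, and let $\mathbf m^{(n)}_x$ be its translates. Then

$$\Phi_n\mathbf S_x=\mathbf S_x+\mathbf m^{(n)}_x-\mathbf m^{(n)}_{x-1},\qquad\Phi_n\mathbf j_x=\mathbf j_x+\dot{\mathbf m}^{(n)}_x.\tag{2.11}$$

The first relation holds because $L_x$ conserves $\mathbf A+\mathbf S_x$. Together with the continuity equation, it shows that $\int_0^t(\Phi_n\mathbf j_x-\mathbf j_x)(u)\,du-\mathbf m^{(n)}_x(t)+\mathbf m^{(n)}_x$ is independent of $x$. By Eq. 2.1, a translation-invariant element of $\mathcal K$ with zero mean vanishes. This proves the second relation, which is the thermal version of Eq. 11 of Ref. [7].

### 2.4. Decorrelation of the transformed current

From now on $t$ is a large parameter, $b=\lceil\ln^2t\rceil$, $g=b^2$ and $j=j_0^z$. A quantity is *negligible*, written $O(t^{-\infty})$, if it decays faster than every power of $t$. Fix $\kappa>0$, and let $n\le t$ and $g\le\ell\le t^{-\kappa}n^2$. We shall prove that, for local $Z$,

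$$|(Z,\Phi_n^hj)|\le\frac{h^2(\ln t)^C}{n^2}\|Z\|_2+O(t^{-\infty})\|Z\|\tag{2.12}$$

in each of two cases:

(i) $Z$ is supported on $x<-g$;

(ii) $Z$ is supported on $x\ge-\ell$, and $h\ge b$.

We first show that a short row is almost a rigid rotation. Let $U$ be a row on a set $\Lambda$ of $\lambda$ sites. For a unit vector $\mathbf e$ put $u_x=\boldsymbol\sigma_x\cdot\mathbf e$ and $u=\prod_{x\in\Lambda}u_x$. Conjugation with $u$ rotates these spins by $\pi$ about $\mathbf e$. If $O$ acts trivially on $V_n$, then

$$\Big\|U^\dagger OU-n\int d\mathbf e\;|\mathbf e\rangle\langle\mathbf e|\otimes uOu\Big\|\le\frac{8\lambda^2}n\|O\|,\tag{2.13}$$

where $|\mathbf e\rangle$ are spin coherent states and $d\mathbf e$ is normalized.

To see this, let $\iota v=\sqrt n\langle\mathbf e|v\rangle$ be the isometric embedding of $V_n$ into $L^2(S^2)$. It satisfies $\iota^\dagger\mathbf e\,\iota=2\mathbf A/(n+1)$ [15]. Hence $\|\iota^\dagger u_x\iota-L_x\|\le2/n$ and $\|u_x\iota-\iota L_x\|^2\le4/n$. With $\Pi=1-\iota\iota^\dagger$ it follows that $\|\Pi u\iota\|\le2\lambda/\sqrt n$. Inserting $\iota\iota^\dagger+\Pi$ between the factors of $u$ gives, by induction, $\|\iota^\dagger u\iota-U\|\le2\lambda^2/n$. One more insertion, in $\iota^\dagger uOu\iota$, gives Eq. 2.13.

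*Case (i).* Use Eq. 2.10 with the open-chain Gibbs state and the trace on the auxiliary spins. Mark the sites $-b,-2b,\dots,-g$. Except with negligible probability, some mark $x$ is free. The interval $\Lambda=[x,1]$ is then independent of everything to its left, and its state $\varrho$ is invariant under rotations and time reversal. Gates beyond site 1 cancel. By the Schwarz inequality, it suffices to bound the operator norm of $\varrho(\mathbb U^\dagger j\,\mathbb U)$ for rows restricted to $\Lambda$.

By Eq. 2.13, $U_i^\dagger\mathbf j_0U_i=G_i\,\mathbf j_0+\mathbf d_i$ with $\|\mathbf d_i\|\le Cg^2/n$. Here $G_i$ is a $3\times3$ matrix of operators on the $i$-th auxiliary spin, with norm at most one. Iteration gives

$$\mathbb U^\dagger\mathbf j_0\mathbb U=G_h\cdots G_1\,\mathbf j_0+\sum_{i=1}^hG_h\cdots G_{i+1}\,U_1^\dagger\cdots U_{i-1}^\dagger\,\mathbf d_i\,U_{i-1}\cdots U_1.\tag{2.14}$$

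We have $\varrho(\mathbf j_0)=0$. Thus $\varrho(\mathbf d_i)=\varrho(U_i^\dagger\mathbf j_0U_i)$ is a Hermitian vector operator on $V_n$, and so a real multiple of $\mathbf A_i$. It is also even under time reversal, so it vanishes. Because $\varrho$ is rotation invariant, Eq. 2.13 shows that each further row changes the partial expectation of $\mathbf d_i$ by at most $Cg^4/n^2$. The total is at most $Ch^2g^4/n^2$, which proves case (i).

*Case (ii).* We may take $h=b$. Indeed $(Z,\Phi_n^hj)=(\Phi_n^{b-h}Z,\Phi_n^bj)$, and $\Phi_n^{b-h}Z$ is a limit of local operators on $x\ge-\ell$ with norm at most $\|Z\|$.

Use Eq. 2.10 with $\varrho_N=\rho^-$, and mark the negative multiples of $b$ down to $-\ell-2g$. Except with negligible probability, every $b$ consecutive marks include a free one. Let $x_*$ be the last free site with $x_*\le-\ell$, and condition on the marks from $x_*$ onward. Denote the resulting state on $x\ge x_*$ by $\varrho$.

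By property (c) and Eq. 2.4, the auxiliary spins arrive at $x_*$ independent of $\varrho$. Up to a negligible error, their state $\nu$ is the auxiliary marginal of $\rho^+$ for the chain ending at $y=x_*-1$. We have $\|B^+\|\le2h/n$. Moreover $\mathrm{tr}_yL_y=1/n$, so Eq. 2.13 with $\lambda=1$ gives $\|\mathrm{tr}_yB^+\|\le16h^2/n^2$. In the Duhamel expansion of $\nu$, the first-order term is proportional to $\mathrm{tr}_yB^+$. By Hölder's inequality the remainder is $O(\|B^+\|^2)$ in trace norm, uniformly in $N$. Hence

$$\|\nu-\mathrm{tr}_A\|_1\le Ch^2/n^2.\tag{2.15}$$

By the Schwarz inequality it now suffices to show, for rows on $[x_*,1]$, that

$$\|\mathrm{tr}_A\,\mathbb U^\dagger j\,\mathbb U\|_\varrho\le n^{-2}.\tag{2.16}$$

The free sites divide $[x_*,1]$ into independent blocks $\Lambda_0,\dots,\Lambda_K$, numbered from the right. Each has at most $g+2$ sites, $\Lambda_0$ contains the sites 0 and 1, and $K\le3\ell$. Write conjugation with the gates of $\Lambda_l$ as $1+\delta_l$, and put $X=(1+\delta_0)j$. Then

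$$\mathbb U^\dagger j\,\mathbb U=\sum_{I\subset\{1,\dots,K\}}\delta_IX,\tag{2.17}$$

where $\delta_I$ is the product of the $\delta_l$, $l\in I$, with smaller indices acting first. Fix an integer $p\ge6/\kappa$.

Consider first the terms with $|I|<p$. Each $\mathrm{tr}_A\delta_IX$ is a signed sum of at most $2^p$ operators $\mathcal E^hj$, where $\mathcal EO=\mathrm{tr}_AU^\dagger OU$ for a single row on at most $p$ blocks. The map $\mathcal E$ preserves vector operators, and the average rotation by $\pi$ multiplies a vector by $-1/3$. By Eq. 2.13, $\|\mathcal E^hj\|\le2^{-h}$ for large $t$. There are only polynomially many such terms, so their sum is negligible.

For the other terms we count powers of $1/n$. Write $F\in\mathcal S(\eta)$ if, for every fixed $r\ge0$, all $r$-fold commutators of $F$ with components of the auxiliary spins have norm at most $\eta(\ln t)^{C_r}$. By the Leibniz rule $X\in\mathcal S(1)$, and conjugation with any of the gate products of one block preserves $\mathcal S(\eta)$. So do partial expectations over sites. For a gate $L$ at site $y$, an operator $F$ trivial on $y$, and an arbitrary operator $F'$,

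$$\begin{aligned}LFL-F&=\tfrac2n\,L\,\sigma_y^a\,[F,A^a],\\ \mathrm{tr}_y(LFL-F)&=-\tfrac2{n^2}\,[A^a,[A^a,F]],\\ \mathrm{tr}_y(LF'L-F')&=\tfrac2n\,[A^a,\mathrm{tr}_y(\sigma^a_yF'L)],\end{aligned}\tag{2.18}$$

with summation over $a$.

Let $F\in\mathcal S(\eta)$ be trivial on $\Lambda_l$, and order the gates of this block site by site. Then $\delta_lF$ is a telescoping sum of terms $V^\dagger(LFL-F)V$, where $V$ is the product of the gates preceding $L$. By the first identity each term lies in $\mathcal S(\eta/n)$, and the gates of $V$ on other sites change it only by $\mathcal S(\eta/n^2)$. After these gates are dropped, the expectation over $\Lambda_l$ reduces to $\mathrm{tr}_y$. By the second and third identities it lies in $\mathcal S(\eta/n^2)$. Thus

$$\delta_lF=F_l'+F_l'',\qquad F_l'\in\mathcal S(\eta/n),\qquad\varrho_{\Lambda_l}(F_l')=0,\qquad F_l''\in\mathcal S(\eta/n^2).\tag{2.19}$$

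For $F$ trivial on the blocks beyond $\Lambda_l$, let $\mathcal R^l_pF$ be the sum of $\delta_IF$ over $I\subset\{l+1,\dots,K\}$ with $|I|\ge p$. Then $\mathcal R^l_0$ is a unitary conjugation, and

$$\mathcal R^l_pF=\sum_{l'>l}\mathcal R^{l'}_{p-1}(F'_{l'}+F''_{l'}).$$

The term $\mathcal R^{l'}_{p-1}F'_{l'}$ has zero expectation over $\Lambda_{l'}$, and the terms with larger $l'$ act trivially on that block. These terms are therefore mutually orthogonal in the product state. We use the triangle inequality for the terms with $F''$. Induction on $p$ gives

$$\|\mathcal R^0_pX\|_\varrho\le(\ln t)^C\Big(\frac{\sqrt K}n+\frac K{n^2}\Big)^p\le(\ln t)^Ct^{-3}.$$

This proves Eq. 2.16, and with it Eq. 2.12.

## 3. Spin superdiffusion

### 3.1. General remarks

Let $X_x$ denote the translates of $X\in\mathcal K$, and define

$$(X,Y)_0=\sum_x(X_x,Y),\qquad\|X\|_0^2=(X,X)_0,\qquad\|X\|_*=\sup_{\sum|c_x|^2=1}\Big\|\sum_xc_xX_x\Big\|_2.\tag{3.1}$$

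Then $M(t)=\|Q_0(t)\|_0^2$. When the correlations $(X_x,X)$ are summable, $\|X\|_*^2$ is the maximum of their Fourier transform, so $\|X\|_0\le\|X\|_*$. Time evolution and the maps $\Phi_n$ preserve $\|\cdot\|_*$. All operators below are components of vector operators, as are their approximants, and so have zero mean. Norms of vectors refer to a single component.

We say that $X$ has *range* $\ell$ if, for each integer $v\ge1$, there is an operator $X^{[v]}$ on $[-v\ell,v\ell]$ with

$$\|X^{[v]}\|\le t^C,\qquad\|X-X^{[v]}\|_2\le C_p(vt)^{-p}\quad\text{for all }p.$$

By Eq. 2.8 with $R=vgn^2$, the operator $\mathbf m^{(n)}$ has range $gn^2$, and $\Phi_n^{\pm1}$ increases a range by at most $gn^2$. Errors only add and operator norms do not grow, so this step may be repeated polynomially often.

If $X$ and $Y$ have range $\ell$, with $g\le\ell\le t^C$, then

$$\sum_{|x|>4\ell}|(X_x,Y)|=O(t^{-\infty}).\tag{3.2}$$

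This follows from Eq. 2.1 with $v=\lfloor|x|/4\ell\rfloor$. Consequently we may replace $X$ by $X^{[1]}$ in the quantities of Eq. 3.1 with negligible error. Since $\|\mathbf m^{(n)}\|_2\le n/2$, it also follows that $\|\mathbf m^{(n)}\|_*\le Cbn^2$.

### 3.2. Upper bound

Fix $0<\sigma<1/4$, and put

$$k=\lceil t^\sigma\rceil,\qquad n_i=\lceil t^{\,i(\sigma/2+\sigma^2)}\rceil,\qquad\ell_i=4kgn_i^2,\qquad s=\lceil2/(3\sigma)\rceil.$$

For $0\le i\le s$ define

$$\Psi_i=\prod_{l=1}^i\Big(\frac1k\sum_{h=0}^{k-1}\Phi_{n_l}^h\Big),\qquad a_i=\|\Psi_ij\|_*.\tag{3.3}$$

Let $O=\sum_xc_x(\Psi_{i-1}j)_x$ with $\sum|c_x|^2=1$, and abbreviate $\Phi=\Phi_{n_i}$. By unitarity,

$$\Big\|\frac1k\sum_{h<k}\Phi^hO\Big\|_2^2\le\frac{2b}k\,a_{i-1}^2+\max_{b\le h<k}|(O,\Phi^hO)|.\tag{3.4}$$

Put $Z=\Psi_{i-1}^\dagger\Psi_{i-1}j$. It has range $\ell_{i-1}$, and $\|Z\|_*\le a_{i-1}$. Because the maps commute,

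$$|(O,\Phi^hO)|\le\sup_q\Big|\sum_xe^{iqx}(Z_x,\Phi^hj)\Big|.$$

By Eq. 3.2 we may restrict the sum to $|x|\le4\ell_i$ and replace $Z$ by $Z^{[1]}$. The terms with $x<-2\ell_{i-1}$ combine into one operator, to which case (i) of Eq. 2.12 applies. The other terms combine into an operator supported on $x\ge-3\ell_{i-1}$. Case (ii) applies to it, since $3\ell_{i-1}\le t^{-\sigma^2}n_i^2$ for large $t$.

Up to negligible errors, both operators have $\|\cdot\|_2\le3\ell_i^{1/2}a_{i-1}$. Hence the maximum in Eq. 3.4 is at most $k^3a_{i-1}/n_i+O(t^{-\infty})$, and

$$a_i^2\le\frac{3b}k\,a_{i-1}^2+\frac{k^7}{n_i^2}.\tag{3.5}$$

As $a_0\le C$ and $n_i^2\ge k^i$, induction gives $a_i^2\le(4b)^ik^{7-i}$. In particular $a_s^2\le t^{-2/3+8\sigma}$.

Write $\mathbf S^-=\Psi_s\mathbf S$ and $\mathbf j^-=\Psi_s\mathbf j$. Iterating and averaging Eq. 2.11 gives

$$\mathbf S^-_x=\mathbf S_x+\mathbf m^-_x-\mathbf m^-_{x-1},\qquad\mathbf j^-_x=\mathbf j_x+\dot{\mathbf m}^-_x.\tag{3.6}$$

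Here $\mathbf m^-$ is an average of sums that contain at most $k$ images of each $\mathbf m^{(n_i)}$ under products of the maps $\Phi$. We have $n_s^2\le4t^{2/3+3\sigma}$. With $\epsilon=5\sigma$ we obtain, for large $t$,

$$\|\mathbf S^-\|_*\le C,\qquad\|\mathbf j^-\|_*\le t^{-1/3+\epsilon},\qquad\|\mathbf m^-\|_*\le t^{2/3+\epsilon},\tag{3.7}$$

and all three operators have range $t^{2/3+\epsilon}$. Integrating Eq. 3.6 in time now yields

$$M(u)^{1/2}\le\|Q_0(u)\|_*\le3\,t^{2/3+\epsilon},\qquad0\le u\le t.\tag{3.8}$$

### 3.3. Lower bound

We need a slowly varying operator that overlaps with the current. Ref. [7] uses a product of the spin density and a quasilocal charge density, with both factors averaged. We apply the same averaging to a truncation of Prosen's operator [6], whose overlap can be controlled at every temperature.

Let $\ell=\lceil t^{2/3+5\epsilon}\rceil$. Let $w(r)$ equal one for $r\le\ell$, decrease linearly to zero at $r=2\ell$, and vanish beyond. Put $\mathbf y=\sum_{r\ge1}w(r)\,\mathbf S_0\times\mathbf S_r$. A bond acting on its own pair of spins produces only a gradient,

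$$i[-\mathbf S_x\cdot\mathbf S_{x+1},\,\mathbf S_x\times\mathbf S_{x+1}]=\tfrac12(\mathbf S_{x+1}-\mathbf S_x).\tag{3.9}$$

Writing $\simeq$ for equality up to differences of translates, we therefore have

$$\dot{\mathbf y}\simeq\frac1\ell\sum_{r=\ell}^{2\ell-1}(\mathbf S_0\times\mathbf j_r-\mathbf j_0\times\mathbf S_{r+1}).$$

Let $\mathbf S^+,\mathbf j^+,\mathbf m^+$ be constructed with the mirror images of the maps $\Phi_n$. They also obey Eqs. 3.6 and 3.7. All these vectors define bounded operators in the thermal representation, because they have uniformly bounded approximants and the thermal vector is separating [12]. Define

$$\tilde{\mathbf y}=\mathbf y+\frac1\ell\sum_{r=\ell}^{2\ell-1}(\mathbf S^-_0\times\mathbf m^+_r-\mathbf m^-_0\times\mathbf S_{r+1}).\tag{3.10}$$

By Eq. 3.6 and the continuity equations,

$$\begin{aligned}\tfrac d{dt}(\mathbf S_0^-\times\mathbf m_r^+)&\simeq\mathbf S_0^-\times(\mathbf j_r^+-\mathbf j_r)-\mathbf j_0^-\times(\mathbf S^+_{r+1}-\mathbf S_{r+1}),\\ \tfrac d{dt}(\mathbf m_0^-\times\mathbf S_{r+1})&\simeq(\mathbf j_0^--\mathbf j_0)\times\mathbf S_{r+1}-(\mathbf S_0^--\mathbf S_0)\times\mathbf j_r.\end{aligned}$$

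Only the averaged currents therefore survive,

$$\dot{\tilde{\mathbf y}}\simeq\frac1\ell\sum_{r=\ell}^{2\ell-1}(\mathbf S^-_0\times\mathbf j^+_r-\mathbf j^-_0\times\mathbf S^+_{r+1}).\tag{3.11}$$

In each product $X_0Y_r$ in Eqs. 3.10 and 3.11, the left factor extends to the left and the right factor to the right. The factors and their approximants commute, so products of approximants approximate the product, which has range $4\ell$. We may thus take $X$ and $Y$ to be supported in $[-\ell/10,\ell/10]$. Eq. 2.1 then gives

$$(X_xY_{x+r},X_0Y_{r'})=(X_x,X_0)(Y_{x+r},Y_{r'})+O\big(t^Ce^{-c\max(\ell,|x|)}\big).$$

Indeed, if $|x|$ and $|x+r-r'|$ are both at most $\ell/4$, the two $X$ are far from the two $Y$. Otherwise an outer factor with zero mean is isolated. For $|x|>5\ell$ the two products, which also have zero mean, are separated from each other. Fourier transformation now gives

$$\Big\|\frac1\ell\sum_rX_0Y_r\Big\|_0\le\ell^{-1/2}\|X\|_*\|Y\|_*+O(t^{-\infty}).$$

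The norm $\|\mathbf y\|_0^2$ is a sum of four-spin correlations. These decay exponentially in the two outer gaps, and also in the middle gap once it exceeds $2\ell$. Hence $\|\mathbf y\|_0^2\le C\ell$. With Eq. 3.7 we find

$$\|\tilde y^z\|_0\le C\ell^{1/2},\qquad\|\dot{\tilde y}^z\|_0\le Ct^{-1/3+\epsilon}\ell^{-1/2}.\tag{3.12}$$

The added terms in Eq. 3.10 have negligible overlap with the current, since $j_x$ cannot be close to both factors. By Eq. 2.1 and dominated convergence,

$$\lim_{t\to\infty}(j,\tilde y^z)_0=\gamma=\sum_{x<x'}\langle j\,(\mathbf S_x\times\mathbf S_{x'})^z\rangle.$$

For the same reason, $\gamma$ is the limit of the corresponding sum in the open chain $[1-N,N]$. In that chain put $Y=\sum_{x<x'}(\mathbf S_x\times\mathbf S_{x'})^z$ and $X=\sum_{x>0}S^z_x$. Then $\dot X=-j$, and Eq. 3.9 gives $\dot Y=\frac12(S^z_N-S^z_{1-N})$. Stationarity of $\langle XY\rangle_N$ implies $\langle jY\rangle_N=\langle X\dot Y\rangle_N$. Using Eq. 2.1 once more,

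$$\gamma=\frac12\lim_{N\to\infty}\Big\langle S^z_N\sum_xS^z_x\Big\rangle_N\ge\frac18e^{-|\beta|}.\tag{3.13}$$

The last inequality is proved in the appendix.

As in Eq. 22 of Ref. [7], we integrate the derivative of $(Q_0(u),\tilde y^z(u))_0$ from $0$ to $t$ and obtain

$$t\,|(j,\tilde y^z)_0|\le M(t)^{1/2}\|\tilde y^z\|_0+t\,\|\dot{\tilde y}^z\|_0\max_{u\le t}M(u)^{1/2}.\tag{3.14}$$

To justify this, carry out the integration for the finite sums $N^{-1/2}\sum_{x=1}^N$ and let $N\to\infty$. Differences of translates drop out in the limit. By Eqs. 3.8 and 3.12 the last term is at most $Ct^{1-\epsilon/2}$. Eqs. 3.12–3.14 therefore give $M(t)\ge ct^2/\ell\ge ct^{4/3-5\epsilon}$.

Since $\epsilon$ can be taken arbitrarily small, we arrive at our main result. *For every real $\beta$ and every $\epsilon>0$ there is a time $t_0$ such that*

$$t^{1/3-\epsilon}\le D_s(t)\le t^{1/3+\epsilon}\qquad\text{for all }t\ge t_0.\tag{3.15}$$

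At $\beta=0$ this agrees with the isotropic result of Ref. [7]. For $\beta\ne0$ it confirms the divergence and the exponent obtained from hydrodynamics [3,4]. The value $0.886J$ given by Eq. 1.2 for this chain has no finite counterpart at any temperature.

### 3.4. Spin conductance and Thouless number

Let $\mu$ be the symmetric positive measure defined by $\sum_x\mathrm{Re}\langle j_x(t)j\rangle=\int\cos\omega t\,d\mu(\omega)$. The real part of the spin conductance of Ref. [1], including any Drude peak, is $N^{-1}\mu$ times a factor that is smooth and positive near $\omega=0$. We have

$$M(t)=\int\frac{4\sin^2(\omega t/2)}{\omega^2}\,d\mu(\omega).$$

Taking $t=1/\omega$ gives $\mu([-\omega,\omega])\le C\omega^{2/3-\epsilon}$. A dyadic sum over higher frequencies then gives $M(t)\le t^2\mu([-\omega,\omega])+C\omega^{-4/3-\epsilon}$. For small $\epsilon$ and $t=\omega^{-1-2\epsilon}$, the last term is much smaller than the lower bound on $M(t)$. Hence

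$$\mu([-\omega,\omega])=\omega^{2/3+o(1)},\qquad\omega\to0.\tag{3.16}$$

The Drude weight $\mu(\{0\})$ vanishes, while the conductance averaged over $[-\omega,\omega]$ diverges as $\omega^{-1/3+o(1)}$. The chain thus belongs to none of the three classes of Ref. [1]: perfect conductor, metal and insulator.

Finally, define $1/E_c$ as the first time at which $tD_s(t)=N^2$. For constant $D_s$ this reproduces Eq. 1.1. For $0<T<\infty$, Eq. 3.15 gives

$$E_c=N^{-3/2+o(1)},\qquad g_0=N^{-1/2+o(1)},\tag{3.17}$$

in place of the diffusive laws $N^{-2}$ and $N^{-1}$.

## 4. Conclusions and open problems

We have proved that spin transport in the spin-1/2 Heisenberg chain has the exponent $z=3/2$ at every positive temperature and for both signs of the exchange. The absence of the Drude peak, which Ref. [1] deduced from spin diffusion, holds even though spin does not diffuse. Three facts allow the passage from infinite to finite temperature. The thermal state is close to a mixture of products of short rotation-invariant blocks. By Eq. 2.7, no such block can undo the loss of memory produced by the free sites. The overlap that drives the anomaly is the positive boundary correlation in Eq. 3.13.

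Our bounds determine the exponent but not the prefactor, which at $T=\infty$ is reported in Ref. [9]. They are not uniform as $T\to0$, and so do not describe the crossover from the low-temperature regime. Eq. 3.8 holds at all wave vectors, so a spin fluctuation of wavelength $N$ cannot relax before the time $N^{3/2-o(1)}$. The matching lower bound has been obtained only at zero wave vector, and the shape of the structure factor remains open. For $d>1$ or $S>1/2$ our argument does not apply, because it relies on Sutherland's relation. There the values of $D_s$ still rest on approximations, such as Eq. 1.2 and its recent successors [16].

## References

1. P. Kopietz, *Thouless number and spin diffusion in quantum Heisenberg ferromagnets*, arXiv preprint (July 1993).
2. M. Žnidarič, Phys. Rev. Lett. **106**, 220601 (2011); M. Ljubotina, M. Žnidarič and T. Prosen, Nat. Commun. **8**, 16117 (2017).
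3. E. Ilievski, J. De Nardis, M. Medenjak and T. Prosen, Phys. Rev. Lett. **121**, 230602 (2018).
4. S. Gopalakrishnan and R. Vasseur, Phys. Rev. Lett. **122**, 127202 (2019).
5. A. Scheie et al., Nat. Phys. **17**, 726 (2021).
6. T. Prosen, Phys. Rev. E **89**, 012142 (2014).
7. K. Takasan, *Microscopic proof of spin transport and crossover exponents in the XXZ chain at infinite temperature*, arXiv:2612.51189.
8. S. Cao, X. Yu and X. Li, Hexagon 2612.10412, as cited in Ref. 7.
9. procrastinine, *Superdiffusion with z = 3/2 in rational spin chains*; TheorySwampland, *Spin transport moments and a reversible fluctuation flow in the infinite-temperature XXX chain*. Public manuscripts, as cited in Ref. 7.
10. H. Araki, Commun. Math. Phys. **14**, 120 (1969); **44**, 1 (1975).
11. A. Bluhm, Á. Capel and A. Pérez-Hernández, Quantum **6**, 650 (2022).
12. O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2* (Springer, 1997).
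13. B. Sutherland, J. Math. Phys. **11**, 3183 (1970); P. P. Kulish, N. Yu. Reshetikhin and E. K. Sklyanin, Lett. Math. Phys. **5**, 393 (1981).
14. A. N. Kirillov and N. Yu. Reshetikhin, J. Phys. A **20**, 1565 (1987). For the related inversion identity at $T=\infty$ see E. Ilievski, M. Medenjak and T. Prosen, Phys. Rev. Lett. **115**, 120601 (2015).
15. E. H. Lieb, Commun. Math. Phys. **31**, 327 (1973).
16. T. Gräßer, M. Ernst and G. S. Uhrig, arXiv:2612.39142.
17. C. M. Fortuin and P. W. Kasteleyn, Physica **57**, 536 (1972).
18. B. Tóth, Lett. Math. Phys. **28**, 75 (1993); M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994).

## Appendix

Here we prove Eqs. 2.2 and 2.5 and the inequality in Eq. 3.13.

*Decomposition of the Gibbs state.* We may assume that $b$ is large. Let $v_i$ be the sum of the two bonds at the mark $x_i$, and put $H_0=H-\sum_iv_i$. The extra system counts as one more site. We first recall Araki's bound [10] on $v_i(\tau)=e^{\tau H_0}v_ie^{-\tau H_0}$.

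In a nested commutator, each new bond either extends the supporting interval, in one of two ways, or lies inside it. With $q$ extensions there are at most $q+2$ inner bonds. If all bonds have norm at most one, the commutator series is therefore dominated by

$$2\sum_{p\ge q\ge0}\frac{z^p}{p!}\binom pq2^q(q+2)^{p-q}=2e^{2z}\exp(2ze^z),\qquad z=2|\tau|.\tag{A.1}$$

Define $\tilde v_i(\tau)$ in the same way, using only the sites at distance less than $b/2$ from $x_i$. The two series agree in all orders $p<b/2-2$. Evaluating Eq. A.1 at $e^2z$ bounds their tails. Thus $\|\tilde v_i(\tau)\|\le C$ and $\|v_i(\tau)-\tilde v_i(\tau)\|\le Ce^{-b}$ for $|\tau|\le|\beta|/2$.

The operator $E=e^{\tau H_0}e^{-\tau H}$ satisfies $E'=-\sum_iv_i(\tau)E$. Let $E_i'=-\tilde v_i(\tau)E_i$ with $E_i(0)=1$, and put $\tilde E=\prod_iE_i$. The $E_i$ have disjoint supports, and they and their inverses have norm at most $C$. Since $H_0$ is decoupled at the marks, $v_i(\tau)$ commutes with all but three of them. Hence the generator in

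$$(\tilde E^{-1}E)'=-\Big[\sum_i\tilde E^{-1}(v_i-\tilde v_i)\tilde E\Big]\,\tilde E^{-1}E$$

has norm at most $Cre^{-b}$. Set $\tau=\beta/2$ and $\Gamma_i=E_iE_i^\dagger$. If $re^{-b}$ is small, which is the only nontrivial case, then $e^{-\beta H}=e^{-\beta H_0/2}EE^\dagger e^{-\beta H_0/2}$ lies between the two operators

$$(1\pm Cre^{-b})\;e^{-\beta H_0/2}\Big(\prod_i\Gamma_i\Big)e^{-\beta H_0/2}.\tag{A.2}$$

There is a constant $c_0>0$ with $c_0\le\Gamma_i\le1/c_0$. In the manner of the random-cluster expansion [17], write $\Gamma_i=c_0+(\Gamma_i-c_0)$ and multiply out. Let $\mathcal C$ be the set of marks at which $c_0$ is chosen. Every term is a positive operator, and normalization gives Eq. 2.2.

Each term factorizes at the sites of $\mathcal C$, and its factors are built from the bond operators with real coefficients. This is property (a). Property (b) follows from $c_0\ge c_0^2\Gamma_i$. Summing over the marks to the left of a free site restores the approximation A.2 for the shorter chain, which is property (c).

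*The operator $\partial$.* With $\mathbf A=\frac12a^\dagger\boldsymbol\sigma a$, the boson commutation relations give

$$\|\partial X\|_{\rm HS}^2=\mathrm{Tr}\,X^\dagger\Big(\frac{n^2-1}2X-2A^aXA^a\Big)=\mathrm{Tr}\,X^\dagger[A^a,[A^a,X]].\tag{A.3}$$

On tensors of rank $l$ the double commutator equals $l(l+1)$. This proves the first part of Eq. 2.5, also for matrices with entries in $\mathcal K$.

For the second part put $\zeta=n/2-1$ and $c_\alpha=\epsilon_{\alpha k}a_k^\dagger$, where $\epsilon_{ij}$ is antisymmetric with $\epsilon_{12}=1$. In the indices of the physical spin, $\mathsf K=nL_x/2$ has the entries $\mathsf K_{\alpha\beta}=a_\beta^\dagger a_\alpha-\zeta\delta_{\alpha\beta}$. Commuting the creation operators outward gives

$$[(\boldsymbol\sigma\cdot\mathbf A)\,\partial X\,(\boldsymbol\sigma\cdot\mathbf A)]_{\alpha\gamma}=\epsilon_{ij}\,(a_i^\dagger\mathsf K_{\alpha\beta}+\epsilon_{i\beta}c_\alpha)\,X\,(\mathsf K_{\beta\gamma}a_j^\dagger-\delta_{\beta j}a_\gamma^\dagger).\tag{A.4}$$

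The term with two factors $\mathsf K$ is $\partial(\mathsf KX\mathsf K)$. The other three are multiples of $c_\alpha Xa_\gamma^\dagger$, with coefficients $-\zeta$, $n-\zeta$ and $-2$. Their sum is zero.

*The boundary correlation.* By reflection we may consider the left end, which we call site 1. We show that $\langle S^z_1\sum_xS^z_x\rangle\ge\frac14e^{-|\beta|}$ in every open chain, using the loop expansions of Ref. [18].

For $\beta\ge0$, the Gibbs operator is a positive combination of permutations. In each term the normalized correlation of $S^z_1$ and $S^z_x$ is $1/4$ if the two sites lie in the same cycle, and zero otherwise. The sum over $x$ is at least $1/4$.

For $\beta<0$, expand $\exp[\frac{|\beta|}2\sum_x(1-P_x)]$, and rotate the even spins by $\pi$ about the $y$ axis. Then $1-P_x$ becomes $\sum_{\alpha,\alpha'}|\alpha\alpha\rangle\langle\alpha'\alpha'|$. The trace of each product is positive, and is represented by disjoint simple loops on a cylinder. The normalized correlation of $S^z_1$ and $S^z_x$ is $(-1)^{x-1}/4$ if the two sites lie on the same loop at time zero. Otherwise it vanishes.

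Each loop can be oriented upward on odd sites and downward on even sites. By the Jordan curve theorem, its successive crossings along the time-zero line have opposite directions. For the loop through site 1 the signs therefore alternate, starting with a plus sign, so every term is nonnegative. A term in which the first bond does not occur contributes $1/4$. Since $0\le1-P_1\le2$, these terms carry a fraction at least $e^{-|\beta|}$ of the partition function. This gives the bound used in Eq. 3.13.
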